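\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\HH{\mathbb{H}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\bH{\mathbf{H}}
\newcommand\fg{\mathfrak{g}}
\newcommand\sC{\mathcal{C}}
\newcommand\sE{\mathcal{E}}
\newcommand\sH{\mathcal{H}}
\newcommand\sL{\mathcal{L}}
\newcommand\sR{\mathcal{R}}
\newcommand\sS{\mathcal{S}}
\newcommand\fD{\mathsf{D}}
\newcommand\fE{\mathsf{E}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\ka{\kappa}
\newcommand\om{\omega}
\newcommand\si{\sigma}
\newcommand\SO{\operatorname{SO}}
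\newcommand\SU{\operatorname{SU}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Imag{\operatorname{Im}}
\newcommand\St{\operatorname{St}}

\begin{document}
\title[Instantons of small charge]
{Instantons of small charge on Riemannian four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Improving a theorem of C. Taubes, \cite{TauIndef}, we show that every closed,
oriented, Riemannian four-manifold carries an irreducible anti-self-dual
$\SU(2)$ connection of charge $k$ whenever $k$ is a power of two with
$k\ge\frac12b^++1$, and always carries one of positive charge at most
$\frac34b^++O(\log b^+)$. The metric is arbitrary. For $b^+\le3$, we finish
the determination of the charges which occur for all manifolds and all metrics.
\end{abstract}
\maketitle

\section{Introduction}
The first question one can ask about a moduli space of anti-self-dual
connections is whether it is empty. A non-zero Donaldson invariant gives
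information about this question, but these invariants vanish on many
four-manifolds. In this note, we prove existence theorems whose only hypothesis
is an inequality between the charge and $b^+$.

Let $(X,g)$ be a smooth, closed, connected, oriented, Riemannian four-manifold.
For $k\ge1$, let $M^*_k(X,g)$ be the moduli space of irreducible anti-self-dual
connections on the $\SU(2)$ bundle of charge $c_2=k$. Taubes proved in
\cite{TauSelfDual,TauIndef} that $M^*_k(X,g)$ is non-empty if
\begin{equation}
\label{eq:Taubes}
b^+(X)\neq2\ \text{ and }\ k\ge\tfrac43b^+(X),
\qquad\text{or}\qquad
b^+(X)=2\ \text{ and }\ k\ge4,
\end{equation}
and that $k\ge b^+(X)$ suffices for generic metrics when $b^+(X)>3$. We know of
no improvement of \eqref{eq:Taubes} in the literature. For simply connected
$X$, however, the expected dimension of $M^*_k(X,g)$ is non-negative as soon as
$k\ge\frac38(1+b^+(X))$. Our main results narrow this gap.

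\begin{thm}
\label{thm:Main}
Let $q$ be a power of two. If
$$
b^+(X)\le 2q-2,
$$
then $M^*_k(X,g)$ is non-empty for every metric $g$ and every positive multiple
$k$ of $q$.
\end{thm}

\begin{thm}
\label{thm:Join}
Let $\alpha(k)$ be the number of ones in the binary expansion of $k$. If
$$
3b^+(X)<4k-2\alpha(k),
$$
then for every metric $g$ there is an $\ell$ with $1\le\ell\le k$ such that
$M^*_\ell(X,g)$ is non-empty. In particular, $M^*_\ell(X,g)$ is always non-empty
for some $\ell$ with
\begin{equation}
\label{eq:Uniform}
1\le \ell\le\tfrac34b^+(X)+\tfrac12\log_2\left(b^+(X)+2\right)+1.
\end{equation}
\end{thm}

For small $b^+$ we obtain a complete answer. The new existence statements in
the following are those with $b=2$ and $k=2,3$, which are excluded in
\eqref{eq:Taubes}.

\begin{thm}
\label{thm:Small}
For $b=0,1,2,3$ put $k_b=1,2,2,4$ respectively. Then $M^*_k(X,g)$ is non-empty
for every $(X,g)$ with $b^+(X)=b$ if and only if $k\ge k_b$.
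\end{thm}

On a K\"ahler surface, $b^+=2p_g+1$ and an irreducible anti-self-dual
connection defines a slope-stable holomorphic bundle, \cite[\S6.1]{DK}.
Theorems \ref{thm:Main} and \ref{thm:Join} thus give:

\begin{cor}
\label{cor:Kahler}
Let $X$ be a compact K\"ahler surface with any K\"ahler class. If $k$ is a power
of two and $k\ge p_g+2$, there is a slope-stable, rank-two vector bundle on $X$
with trivial determinant and $c_2=k$. There is also such a bundle with
$0<c_2\le\frac32p_g+\frac12\log_2(2p_g+3)+\frac74$.
\end{cor}

For projective surfaces, D. Gieseker constructed such bundles for
$c_2\ge4(\lfloor p_g/2\rfloor+1)$ in \cite{Gieseker}, and I. Artamkin
constructed unobstructed ones for $c_2>3\max(1,p_g)$ (see \cite[\S1]{LiQin}).
R. Brussee, \cite{Brussee}, used Donaldson invariants to find semistable bundles
with small $c_2$, but when the determinant is trivial his conclusion does not
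exclude the trivial bundle.

As in \cite{TauIndef}, we graft concentrated instantons onto the product
connection. The obstruction to solving the anti-self-dual equation is then a
section of the sum of $b^+$ copies of a three-plane bundle $V$ over the space of
gluing parameters. S. Donaldson used the mod two Euler class, $w_3(V)^{b^+}$, of
this bundle in \cite{DonConn} to study manifolds with $b^+\le 2$. If the $k$
centers are held fixed, the parameter space has dimension only $4k-4$ modulo
scaling, which is too small for Theorem \ref{thm:Main}. We therefore let the
centers revolve about one another in nested antipodal pairs and divide by the
resulting permutations. Cycles of this kind were used by C. Boyer and B. Mann,
\cite{BoyerMann}, to produce homology classes in the moduli spaces of $S^4$.
Characteristic classes of unordered configuration spaces play a similar role in
the theory of $k$-regular maps, \cite{CohenHandel,Chisholm,BCCLZ}. What is new
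here is the computation of the powers of $w_3(V)$ on these cycles, in
\S\ref{sec:SW}, and on joins of related spaces, in \S\ref{sec:Join}. Neither
computation requires any knowledge of the harmonic forms of $g$.

We do not determine the optimal bound for large $b^+$. In \S\ref{sec:Compare},
we show that Theorem \ref{thm:Main} gives the least possible charge when
$b^+=0,1,2,3$ or $5$ and describe what remains open.

\section{Preliminaries}
\label{sec:Prelim}

\subsection{The product connection and the standard instanton}
Let $\fg=\mathfrak{su}(2)=\Imag\HH\cong\RR^3$, with the adjoint action of
$G=\SO(3)$. Let $\sH^+$ be the space of self-dual harmonic two-forms on $X$ and
let $\Pi$ be the orthogonal projection of $L^2(X;\La^+\otimes\fg)$ onto
$\sH^+\otimes\fg$. Hodge theory gives a bounded, $G$-equivariant operator
$$
P_0:L^2(X;\La^+\otimes\fg)\to L^2_1(X;\La^1\otimes\fg)\subset L^4
\quad\text{with}\quad d^+P_0=1-\Pi.
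$$
In the gauge which is singular at the origin, the charge-one anti-self-dual
connection on $\RR^4=\HH$ is
$$
I=\frac{\Imag(y\,d\bar y)}{|y|^2(1+|y|^2)}.
$$
Thus $|I|\le C|y|^{-1}(1+|y|^2)^{-1}$. The curvature satisfies
$|F_I|\le C(1+|y|^2)^{-2}$ and has rank three at each point as a map
$\La^2\to\fg$. Because this connection is unobstructed on the round
four-sphere, \cite{AHS}, the operator $d^+_I$ has a bounded right inverse
$P:L^2\to L^2_1$ there. By conformal invariance, on $\RR^4$ we have
\begin{equation}
\label{eq:P}
d_I^+P\eta=\eta,\qquad
\|P\eta\|_{L^4}+\|d_IP\eta\|_{L^2}\le C\|\eta\|_{L^2}.
\end{equation}
We will use the following regularity result.

\begin{thm}
\label{thm:Reg}
\cite[\S1]{Uhl}, \cite[\S4.4]{DK}
An anti-self-dual connection of class $L^2_1$ is locally gauge equivalent to a
smooth connection.
\end{thm}

Gauge transformations between smooth connections are smooth, so such a
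connection defines a smooth anti-self-dual connection on a smooth bundle. The
charge is unchanged because it is given by the Chern--Weil integral, which is
continuous on $L^2_1$.

\subsection{Configurations}
\label{subsec:Config}
Fix a closed coordinate ball $B\subset X$, identified with the unit ball in
$\RR^4$, and a smooth, oriented, orthonormal frame $f_x:\RR^4\to T_xX$ for
$x\in B$.

\begin{defn}
For $\delta>0$, let $\sC_k(\delta)$ be the space of probability measures
$$
c=\sum_{i=1}^{m}\la_i[x_i,R_i],\qquad 1\le m\le k,\quad\la_i>0,
$$
on $B\times G$, where $[x,R]$ is a unit point mass and the points $x_i$ are at
distance at least $3\delta$ from each other in $X$. We write $|c|=m$.
\end{defn}

With the weak topology, $\sC_k(\delta)$ is compact and metrizable, and $G$ acts
on it by left multiplication on the $R_i$. If $c_n\to c$ then, after passing to
a subsequence and relabeling, $|c_n|$ is constant, the triples $(\la_i,x_i,R_i)$
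converge, and $c$ is obtained by discarding those with $\la_i\to0$.

A \emph{family of charge $k$} is a compact $G$-space $Y$ with a continuous
$G$-map to $\sC_k(\delta)$ for some $\delta$. We may always decrease $\delta$.
For $\theta\in S^3$, let $j_\theta(x,R)=(\frac13x+\frac12\theta,R)$ and consider
\begin{equation}
\label{eq:Sum}
(\theta,\nu,c,c')\mapsto \nu\,(j_\theta)_*c+(1-\nu)\,(j_{-\theta})_*c',
\qquad \nu\in[0,1].
\end{equation}
If $Y$ and $Y'$ are families of charges $k$ and $k'$, then \eqref{eq:Sum} with
$\theta$ fixed makes the join $Y*Y'$ a family of charge $k+k'$. Letting $\theta$
vary, we see that
\begin{equation}
\label{eq:Double}
S^3\times_{C_2}(Y\times Y)\subset S^3\times_{C_2}(Y*Y)
\end{equation}
are families of charge $2k$. Here the group $C_2$ of order two acts antipodally
on $S^3$ and exchanges the two copies of $Y$, and the subspace is given by
$\nu=\frac12$.

\section{The obstruction map}
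\label{sec:Obstruction}
The following is a form of the gluing construction of \cite{TauIndef,DonConn}.
We need a single continuous map on all of $\sC_k(\delta)$, including the points
where some of the scales vanish, so we give a proof. It follows the parametrix
method of \cite[\S7.2]{DK}.

\begin{prop}
\label{prop:Glue}
Fix $k$ and a small $\delta>0$. For all sufficiently small $\eps>0$, there is a
continuous, $G$-equivariant map
$$
s_\eps:\sC_k(\delta)\to\sH^+\otimes\fg
$$
such that $M^*_{|c|}(X,g)$ is non-empty whenever $s_\eps(c)=0$.
\end{prop}

In this section, constants $C$ depend only on $(X,g)$, $k$, $\delta$, and fixed
cutoff functions. For $c\in\sC_k(\delta)$, put $\rho_i=\eps\la_i$, let $r_i$ be
the distance from $x_i$, and define
$$
\phi_i(y)=\exp_{x_i}(\rho_if_{x_i}y),\qquad |y|\le\delta/\rho_i.
$$
The metric $\rho_i^{-2}\phi_i^*g$ differs from the Euclidean one by
$O(\rho_i^2|y|^2)$. Hence the operator $U_i=R_i(\phi_i^{-1})^*$ on $\fg$-valued
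forms and its inverse are uniformly bounded for the $L^4$ norm on one-forms and
the $L^2$ norm on two-forms. Let $\chi$ be a cutoff function equal to one on
$[0,\delta/2]$ and to zero on $[\delta,\infty)$. The form
$$
A_c=\sum_i\chi(r_i)\,U_iI
$$
is a smooth connection on an $\SU(2)$ bundle of charge $|c|$, written in a
trivialization over $X-\{x_i\}$. We use this trivialization to regard $L^p$ forms
with values in the adjoint bundle as $\fg$-valued forms, so that the $L^p$
spaces below do not depend on $c$.

\begin{lem}
\label{lem:Error}
The map $c\mapsto F^+_{A_c}\in L^2$ is continuous and
$\|F^+_{A_c}\|_{L^2}\le C\eps^{3/2}$.
\end{lem}

\begin{proof}
On the ball $r_i\le\delta$, we have $|(U_iF_I)^+|\le Cr_i^2|U_iF_I|$, while
$|U_iI|\le C\rho_i^2$ where $r_i\ge\delta/2$. Therefore, on this ball,
$$
|F^+_{A_c}|\le C\rho_i^2(\rho_i^2+r_i^2)^{-1}
\le C\min\left(1,\rho_i^{3/2}r_i^{-3/2}\right).
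$$
The estimate follows because $r_i^{-3/2}\in L^2$, and continuity follows from
dominated convergence.
\end{proof}

Let $L\ge3$ satisfy $\eps L^3\le\delta/2$. Fix a smooth function
$\beta:\RR\to[0,1]$ equal to one on $(-\infty,0]$ and to zero on $[1,\infty)$.
With $l_i=\log(r_i/\rho_i)/\log L$, define
$$
\beta_i=\beta(l_i-2)\quad(i\ge1),\qquad \beta_0=1-\sum_{i\ge1}\beta(l_i-1).
$$
For $i\ge1$, let $\gamma_i$ be the characteristic function of the ball
$r_i\le L^2\rho_i$, and let $\gamma_0=1-\sum_{i\ge1}\gamma_i$. For all $i\ge0$,
\begin{equation}
\label{eq:Cutoff}
\beta_i\gamma_i=\gamma_i,\qquad
\|d\beta_i\|_{L^4}\le C(\log L)^{-3/4},\qquad
\|\beta_0A_c\|_{L^4}\le CL^{-2}.
\end{equation}
For $i\ge1$, let $P_i=U_iP\pi^+U_i^{-1}$, where $\pi^+$ is the Euclidean
self-dual projection. For $\xi\in L^2(X;\La^+\otimes\fg)$, set
$$
Q_c\xi=\sum_{i\ge0}\beta_iP_i(\gamma_i\xi),\qquad
E_c\xi=d^+_{A_c}Q_c\xi-\xi+\Pi\xi.
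$$
As a one-form with values in the adjoint bundle, $Q_c\xi$ is of class $L^2_1$.

\begin{lem}
\label{lem:Parametrix}
We have
\begin{align*}
\|Q_c\xi\|_{L^4}+\|d_{A_c}Q_c\xi\|_{L^2}&\le C\|\xi\|_{L^2},\\
\|E_c\xi\|_{L^2}&\le C\left((\log L)^{-3/4}+\eps L^3\right)\|\xi\|_{L^2}.
\end{align*}
For fixed $\eps$, $L$ and $\xi$, the maps $c\mapsto Q_c\xi\in L^4$ and
$c\mapsto E_c\xi\in L^2$ are continuous.
\end{lem}

\begin{proof}
For $i\ge1$ we have $A_c=U_iI$, and hence $d_{A_c}U_i=U_id_I$, on the support of
$\beta_i$. The first estimate now follows from \eqref{eq:P}, \eqref{eq:Cutoff},
and H\"older's inequality. For the second, write
\begin{equation}
\label{eq:E}
\begin{aligned}
E_c\xi={}&\Pi(1-\gamma_0)\xi+(1-\beta_0)\Pi\gamma_0\xi\\
&+\sum_{i\ge0}(d\beta_i\wedge P_i\gamma_i\xi)^+
 +[\beta_0A_c\wedge P_0\gamma_0\xi]^+\\
&+\sum_{i\ge1}\left(\beta_i(U_id_IP\pi^+U_i^{-1}\gamma_i\xi)^+-\gamma_i\xi\right).
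\end{aligned}
\end{equation}
Harmonic forms are bounded, and $1-\gamma_0$ and $1-\beta_0$ are supported on a
set of volume at most $C(\eps L^2)^4$, so the first line has norm at most
$C(\eps L^2)^2\|\xi\|_{L^2}$. The second line is estimated by \eqref{eq:Cutoff}.
By \eqref{eq:P}, the third line would vanish if the self-dual projection of
$\phi_i^*g$ were $\pi^+$. These projections differ by $O((\eps L^3)^2)$ on the
support of $\beta_i$. This proves the second estimate.

Now let $c_n\to c$, labeled as in \S\ref{subsec:Config}. If $\la_i$ has a
positive limit, then each term with index $i\ge1$ in $Q_c$ or in \eqref{eq:E} is
a composition of uniformly bounded, strongly convergent operators, and so it
converges. If $\la_i\to0$, then $\gamma_i\xi\to0$ in $L^2$ and these terms tend
to zero. The functions $\beta_0$ and $\gamma_0$ converge boundedly almost
everywhere. Hence $P_0\gamma_0\xi$ and $\beta_0P_0\gamma_0\xi$ converge in $L^4$
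and the first line of \eqref{eq:E} converges in $L^2$.

It remains to consider the products of $P_0\gamma_0\xi$ with $d\beta_0$ and
$\beta_0A_c$. On a ball $r_i\le\delta$ for which $\la_i$ has a positive limit,
these two forms converge in $L^4$. If $\la_i\to0$, they are bounded in $L^4$ on
this ball and tend to zero uniformly outside each neighborhood of $\lim x_i$.
Their products with an $L^4$-convergent sequence therefore tend to zero in $L^2$
there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Glue}]
Fix $L$ so large that $\|E_c\|\le\frac14$ for all small $\eps$. For $a=Q_c\xi$,
the equation
\begin{equation}
\label{eq:Extended}
F^+_{A_c+a}+\Pi\xi=0
\end{equation}
is equivalent to
$$
\xi=-F^+_{A_c}-E_c\xi-(Q_c\xi\wedge Q_c\xi)^+.
$$
By Lemmas \ref{lem:Error} and \ref{lem:Parametrix}, for small $\eps$ the
right-hand side is a contraction, with constant $\frac12$, of a ball about zero
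in $L^2$ which does not depend on $c$. It is continuous in $c$ for fixed $\xi$.
Thus its fixed point $\xi_c$ is continuous in $c$, and
\begin{equation}
\label{eq:Size}
\|\xi_c\|_{L^2}\le C\eps^{3/2}.
\end{equation}
For $R\in G$ we have $A_{Rc}=RA_c$ and $Q_{Rc}R=RQ_c$, so $\xi_{Rc}=R\xi_c$ by
uniqueness. Define $s_\eps(c)=\Pi\xi_c$.

If $s_\eps(c)=0$, then $A=A_c+Q_c\xi_c$ is anti-self-dual by
\eqref{eq:Extended}, and Theorem \ref{thm:Reg} gives a smooth solution of charge
$|c|$. By \eqref{eq:Size} and Lemma \ref{lem:Parametrix}, $U_1^{-1}F_A$ is within
$C\eps^{3/2}$ of $F_I$ in $L^2$ on the unit ball. The curvature of a reducible
connection has rank at most one at each point, and $F_I$ is at a positive $L^2$
distance from the set of such forms. Hence $A$ is irreducible when $\eps$ is
small.
\end{proof}

\section{Stiefel--Whitney classes of the obstruction bundle}
\label{sec:SW}
From now on, cohomology has coefficients in $\FF=\mathbb{Z}/2$. For $q$ a power
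of two, define closed manifolds with free $G$-actions by
$$
N_1=G,\qquad N_{2q}=S^3\times_{C_2}(N_q\times N_q).
$$
The quotient $\bar N_q=N_q/G$ has dimension $6q-6$ and carries the oriented
three-plane bundle $V=N_q\times_G\fg$. Write $w_i=w_i(V)$. For $q\ge2$, let $\sL$
be the pullback of the tautological line bundle by the projection
$\bar N_q\to S^3/C_2$, and put
\begin{equation}
\label{eq:e}
t=w_1(\sL),\qquad e=w_3(V\otimes\sL)=w_3+w_2t+t^3.
\end{equation}

\begin{lem}
\label{lem:Base}
We have $\langle w_3^2,[\bar N_2]\rangle=\langle e^2,[\bar N_2]\rangle=1$.
\end{lem}

\begin{proof}
Let $\iota:\RR^2\to\RR^3$ be the standard inclusion. For $\theta\in S^3$, let
$S_\theta=\left(\begin{smallmatrix}\theta_1&\theta_3\\
\theta_3&\theta_2\end{smallmatrix}\right)$, so that $2\pm S_\theta$ is positive
definite. Define $\Psi^\pm:S^3\times G\times G\to\Hom(\RR^2,\RR^3)$ by
$$
\Psi^\pm(\theta,R_1,R_2)=R_1\iota(2+S_\theta)\pm R_2\iota(2-S_\theta).
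$$
These maps are $G$-equivariant and
$\Psi^\pm(-\theta,R_2,R_1)=\pm\Psi^\pm(\theta,R_1,R_2)$. Thus $\Psi^+$ is a
section of $V^{\oplus2}$ and $\Psi^-$ is a section of $(V\otimes\sL)^{\oplus2}$.

By the polar decomposition, $\mu(R,S)=R\iota S$ is a diffeomorphism from the
product of $G$ and the positive definite symmetric matrices onto the space of
injective maps $\RR^2\to\RR^3$. Hence $\Psi^\pm$ vanishes exactly when
$S_\theta=0$ and $R_2\iota=\mp R_1\iota$. The first condition determines
$\theta$ up to sign and the second determines $R_1^{-1}R_2$, so each section has
one zero on $\bar N_2$. At this zero, the derivative of $\Psi^\pm$ in the
variables $(\theta,R_1)$ is
$$
(\dot\theta,\dot R_1)\mapsto d\mu_{(R_1,2)}(\dot R_1,2S_{\dot\theta}),
$$
which is an isomorphism. The zero is therefore transverse.
\end{proof}

\begin{prop}
\label{prop:Top}
For every power of two $q$, we have $\langle w_3^{2q-2},[\bar N_q]\rangle=1$.
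\end{prop}

\begin{proof}
The case $q=1$ is trivial and the case $q=2$ is in Lemma \ref{lem:Base}. Assume
the result for some $q\ge2$ and put $b=2q-2$. Choose a smooth $G$-map
$\Psi:N_q\to\fg^{\oplus b}$ transverse to zero. Its zero set consists of $m$
orbits, where $m$ is odd. The maps
$$
(\theta,n_1,n_2)\mapsto\Psi(n_1)\pm\Psi(n_2)
$$
together define a transverse section of
$V^{\oplus b}\oplus(V\otimes\sL)^{\oplus b}$ over $\bar N_{2q}$, which vanishes
where $\Psi(n_1)=\Psi(n_2)=0$. The part of this locus where $n_1$ and $n_2$ lie
in the same orbit consists of $m$ copies of $\bar N_2$, on which $V$ and $\sL$
restrict to the bundles of the same names. The rest consists of $\binom m2$
copies of $S^3\times(G\times G)/G$, on which $V$ and $\sL$ are trivial. Thus,
$$
\langle w_3^b\,e^b\,e^2,[\bar N_{2q}]\rangle=m\langle e^2,[\bar N_2]\rangle=1.
$$
Because $t^4=0$, equation \eqref{eq:e} gives $e^4=w_3^4$. As $b+2$ is divisible
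by four, we conclude that $w_3^be^{b+2}=w_3^{2b+2}=w_3^{4q-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Write $k=mq$ and choose distinct points $x_1,\dots,x_m\in B$. The map
$R\mapsto\frac1m\sum_i[x_i,R]$ makes $N_1$ a family of charge $m$. By
\eqref{eq:Double}, $N_q$ is then a family of charge $k$, and every $c$ in its
image has $|c|=k$. The map $s_\eps$ of Proposition \ref{prop:Glue} pulls back to
a section of $V^{\oplus b^+(X)}$ over $\bar N_q$. The top Stiefel--Whitney class
of this bundle divides $w_3^{2q-2}$ and so is non-zero by Proposition
\ref{prop:Top}. Hence the section has a zero.
\end{proof}

\section{Joins of families}
\label{sec:Join}
To treat charges which are not powers of two, we take joins of the families
$$
Y_1=G,\qquad Y_{2q}=S^3\times_{C_2}(Y_q*Y_q),
$$
where $Y_q$ has charge $q$. The largest non-zero power of $w_3$ does not behave
well under joins, so we replace it with an invariant which does.

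\subsection{Depth}
Let $K\cong C_2\times C_2$ be the group of diagonal matrices in $G$. Then
$$
\sR=H^*(BK)=\FF[z_1,z_2,z_3]/(z_1+z_2+z_3),
$$
and the Stiefel--Whitney classes $w_2,w_3$ of the representation $\fg$ are the
elementary symmetric functions of the $z_i$. They are coprime in $\sR$. We will
use the dual Stiefel--Whitney classes, in the form
$$
h_n=(z_1^{n+3}+z_2^{n+3}+z_3^{n+3})/w_3\in\sR .
$$
Newton's identities give
\begin{equation}
\label{eq:h}
h_2=w_2,\qquad h_3=w_3,\qquad h_6=w_2^3+w_3^2,\qquad h_7=w_2^2w_3.
\end{equation}

For a finite group $\Gamma$, we work in the derived category of chain complexes
of $\FF\Gamma$-modules. We write $M[n]$ for $M$ with its degrees raised by $n$,
and $\bH^n_\Gamma(M)=\Hom(\FF,M[n])$ for hypercohomology. A complex is
\emph{$n$-connective} if its homology vanishes in degrees less than $n$. The
truncation $M\to\tau_{\le n}M$ kills the homology in degrees greater than $n$.
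Its fiber is $(n+1)$-connective, and every morphism from an $(n+1)$-connective
complex to $\tau_{\le n}M$ is zero.

For a finite $K$-complex $Y$ with cone $CY$, let $\sS(Y)$ be the reduced chain
complex of $CY/Y$. The vertex of the cone defines the morphism $u_Y$ in an exact
triangle
\begin{equation}
\label{eq:Triangle}
C_*(Y)\longrightarrow\FF\xrightarrow{\ u_Y\ }\sS(Y).
\end{equation}
The homeomorphism $C(Y*Y')\cong CY\times CY'$ and the shuffle map give
\begin{equation}
\label{eq:Smash}
\sS(Y*Y')\cong\sS(Y)\otimes\sS(Y'),\qquad u_{Y*Y'}=u_Y\otimes u_{Y'},
\end{equation}
compatibly with the exchange of the factors when $Y=Y'$.

\begin{defn}
We say that $Y$ has \emph{depth at least $n$} if $u_Y$ factors through an
$n$-connective complex.
\end{defn}

\begin{lem}
\label{lem:Depth}
Let $Y$ and $Y'$ have depths at least $n$ and $n'$. Then $Y*Y'$ has depth at
least $n+n'$. If $3b<n$, then every $K$-map $Y\to\fg^{\oplus b}$ has a zero.
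\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:Smash}. If there is a $K$-map without
zeros, then $w_3^b$ vanishes in $H^*_K(Y)$. By \eqref{eq:Triangle}, the non-zero
morphism $w_3^b:\FF\to\FF[3b]$ then factors through $u_Y$, and hence through an
$n$-connective complex. This forces $n\le3b$.
\end{proof}

We will show that $Y_q$ has depth at least $4q-2$. The induction requires a more
precise statement.

\begin{defn}
We say that $Y$ has \emph{type $d$} if the image of $u_Y$ in the $\sR$-module
$\bH^*_K(\tau_{\le d+1}\sS(Y))$ has the form $h_dv_0+h_{d+1}v_1$.
\end{defn}

Suppose that $Y$ has type $d$. Let $M_0=\FF[d]\oplus\FF[d+1]$, so that
$\bH^*_K(M_0)$ is free on classes $a_0,a_1$ of degrees $-d$ and $-d-1$. Let $M$
be the homotopy pullback of $\sS(Y)\to\tau_{\le d+1}\sS(Y)$ along the morphism
$(v_0,v_1)$ from $M_0$. We obtain an exact triangle and a factorization of
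$u_Y$,
\begin{equation}
\label{eq:Model}
M_1\to M\to M_0\xrightarrow{\ \partial_0\ }M_1[1],\qquad
\FF\xrightarrow{\ u\ }M\to\sS(Y).
\end{equation}
Here $M_1$ is the fiber of the truncation, and so is $(d+2)$-connective, and the
image of $u$ in $\bH^0_K(M_0)$ is $u_0=h_da_0+h_{d+1}a_1$. In particular, $M$ is
$d$-connective, so \emph{a complex of type $d$ has depth at least $d$}.

\begin{lem}
\label{lem:TypeG}
The space $Y_1=G$ has type $2$, with $M_1=\FF[4]$.
\end{lem}

\begin{proof}
The homology of $\sS(G)$ is $\FF$ in each of the degrees $2,3,4$ and is zero
otherwise. The classes $w_2,w_3$ lift to $H^*_G(CG,G)=\tilde H^*(BG)$. Their
images in $H^*(CG,G)$ are non-zero, because the generators of $H^1(G)$ and
$H^2(G)$ transgress to $w_2$ and $w_3$ in the universal bundle, \cite{Borel}.
Restricting to $K$, we obtain an isomorphism
$\tau_{\le3}\sS(G)\cong\FF[2]\oplus\FF[3]$ taking $u_G$ to $(w_2,w_3)=(h_2,h_3)$.
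\end{proof}

\subsection{Extended squares}
Let $\Gamma=K\times C_2$, so that $H^*(B\Gamma)=\sR[t]$, and let
$e=w_3+w_2t+t^3=\prod_i(z_i+t)$. The tensor square $M\mapsto M^{\otimes2}$, with
$C_2$ exchanging the factors, preserves quasi-isomorphisms. It thus defines a
(non-additive) functor from the derived category of $K$ to that of $\Gamma$. This
functor takes $h:\FF\to\FF[n]$ to the total Steenrod square $\St(h)$, where
$\St:\sR\to\sR[t]$ is the ring homomorphism with $\St(z_i)=z_i(z_i+t)$ (see
\cite[Ch.~VII]{SteenrodEpstein}).

\begin{lem}
\label{lem:Steenrod}
If $d+2$ is a power of two, then
\begin{align*}
e\St(h_d)&=h_{2d+3}+t\,h_{2d+2}+t^{d+2}h_{d+1}+t^{d+3}h_d,\\
e\St(h_{d+1})&=h_{2d+5}+t^2h_{2d+3}+t^{d+2}h_{d+3}+t^{d+4}h_{d+1}.
\end{align*}
\end{lem}

\begin{proof}
Because $\St(w_3)=w_3e$, we have
$w_3e\St(h_n)=\sum_iz_i^{n+3}(z_i+t)^{n+3}$. Expand this using
$(z_i+t)^{d+2+j}=(z_i^{d+2}+t^{d+2})(z_i^j+t^j)$ for $j=1,2$.
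\end{proof}

Let $W$ be the complex with $\FF C_2$ in each degree $\le3$, whose differentials
are multiplication by the sum of the two group elements. Its only homology is
$\FF$ in degree three, and $W/W_{<0}$ is the cellular chain complex of $S^3$. For
a bounded complex $N$ of $\FF\Gamma$-modules, define complexes of
$\FF K$-modules
$$
\fE(N)=W\otimes_{C_2}N,\qquad \fD(N)=(W/W_{<0})\otimes_{C_2}N.
$$
Since $W[-3]$ is dual to the standard resolution for $C_2$, we have
$\bH^n_K(\fE(N))=\bH^{n+3}_\Gamma(N)$. Multiplication by $t$ is induced by the
inclusion $W[-1]=W_{\le2}\subset W$, so there is a natural exact triangle
\begin{equation}
\label{eq:ED}
\fE(N)[-4]\xrightarrow{\ t^4\ }\fE(N)\xrightarrow{\ p\ }\fD(N).
\end{equation}
For $N=\FF$, the composition of $p$ with the augmentation
$\fD(\FF)=C_*(\RR\PP^3)\to\FF$ takes an element of $\sR[t]$ to its coefficient of
$t^3$. In particular, it takes $e$ to $1$.

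\begin{prop}
\label{prop:Type}
For every power of two $q$, the space $Y_q$ has type $4q-2$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:TypeG} and induction, we may assume that $Y=Y_q$ has type
$d=4q-2$. We use the notation of \eqref{eq:Model}. Let
$T=\tau_{\le2d+3}\sS(Y_{2q})$ and let $\bar u\in\bH^0_K(T)$ be the image of
$u_{Y_{2q}}$. We must show that
\begin{equation}
\label{eq:Goal}
\bar u\in h_{2d+2}\bH^*_K(T)+h_{2d+3}\bH^*_K(T).
\end{equation}

\emph{Step 1: a formula for $\bar u$.}
The map $S^3\times_{C_2}C(Y*Y)\to CY_{2q}$, which identifies all the vertices to
one, gives by \eqref{eq:Smash} a morphism $\fD(\sS(Y)^{\otimes2})\to\sS(Y_{2q})$.
Composing with the morphism from $\fD(M^{\otimes2})$ and truncating, we obtain
$j:\fD(M^{\otimes2})\to T$. The morphism $j\circ\fD(u^{\otimes2})$ is the
augmentation of $\fD(\FF)$ followed by $\bar u$. Hence
$$
\bar u=j\,p\,(e\cdot u^{\otimes2}),\qquad
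e\cdot u^{\otimes2}\in\bH^3_\Gamma(M^{\otimes2})=\bH^0_K(\fE(M^{\otimes2})).
$$

\emph{Step 2: passing from $M$ to $M_0$.}
Represent $M\to M_0$ by a surjection of bounded complexes with kernel $M_1$. Put
$M'=M^{\otimes2}/M_1^{\otimes2}$ and $Z=M_1\otimes M_0$. There is an exact
sequence
\begin{equation}
\label{eq:Induced}
0\to(M_1\otimes M_0)\oplus(M_0\otimes M_1)\to M'\to M_0^{\otimes2}\to0,
\end{equation}
whose first term is induced from the $K$-complex $Z$. The functor $\fE$ takes
this term to $W\otimes Z\cong Z[3]$, so we have an exact triangle
\begin{equation}
\label{eq:ETriangle}
Z[3]\to\fE(M')\to\fE(M_0^{\otimes2})\xrightarrow{\ \partial\ }Z[4].
\end{equation}
Because $\fD(M_1^{\otimes2})$ is $(2d+4)$-connective, $j$ factors through a
morphism $j':\fD(M')\to T$. Because $Z[3]$ is $(2d+5)$-connective, $j'p$ factors
through a morphism $\psi:\fE(M_0^{\otimes2})\to T$. By Step 1,
\begin{equation}
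\label{eq:ubar}
\bar u=\psi(e\cdot u_0^{\otimes2}).
\end{equation}
By \eqref{eq:ED}, the morphism $\psi\circ t^4$ vanishes on $\fE(M')[-4]$. Hence
\eqref{eq:ETriangle} gives a morphism $\psi':Z\to T$ with
\begin{equation}
\label{eq:t4}
\psi(t^4\zeta)=\psi'(\partial\zeta)
\quad\text{for all }\zeta\in\bH^*_\Gamma(M_0^{\otimes2}).
\end{equation}
The quotient of $M'$ by $M_0\otimes M_1$ is $M\otimes M_0$. Applying Shapiro's
lemma to \eqref{eq:Induced}, we therefore find
\begin{equation}
\label{eq:Shapiro}
\partial\zeta=(\partial_0\otimes1)(\zeta|_K).
\end{equation}
In particular, $\partial$ kills the multiples of $t$, and so $\psi$ kills the
multiples of $t^5$. The maps $\psi$, $\psi'$ and $\partial$ are $\sR$-linear on
hypercohomology.

\emph{Step 3: the computation on $M_0^{\otimes2}$.}
We have $M_0^{\otimes2}=\FF[2d]\oplus\FF[2d+2]\oplus\FF C_2[2d+1]$, so
$$
\bH^*_\Gamma(M_0^{\otimes2})=\sR[t]\si_0\oplus\sR[t]\si_1\oplus\sR\,\si_{01},
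\qquad t\si_{01}=0.
$$
The classes $\si_0$, $\si_1$, $\si_{01}$ restrict on $K$ to $a_0\otimes a_0$,
$a_1\otimes a_1$, and $a_0\otimes a_1+a_1\otimes a_0$ respectively, and
$$
u_0^{\otimes2}=\St(h_d)\si_0+\St(h_{d+1})\si_1+h_dh_{d+1}\si_{01}.
$$
The classes $\psi(\si_1)$ and $\psi(\si_{01})$ are morphisms to $T$ from
$\FF[2d+5]$ and $\FF[2d+4]$, so they vanish. Since $d+3\ge5$, Lemma
\ref{lem:Steenrod} and \eqref{eq:ubar} give
$$
\bar u=h_{2d+2}\,\psi(t\si_0)+h_{2d+3}\,\psi(\si_0+t^2\si_1)
+\psi\left(t^{d+2}(h_{d+1}\si_0+h_{d+3}\si_1)\right).
$$
If $q\ge2$, then $d+2\ge5$, the last term vanishes, and \eqref{eq:Goal} holds.

\emph{Step 4: the case $q=1$.}
Here $d=2$ and $h_5=(z_1+z_2+z_3)^8/w_3=0$, so by \eqref{eq:t4} the last term is
$\psi'(w_3\partial\si_0)$. Let $a_2$ be the generator of
$\bH^*_K(M_1)=\bH^*_K(\FF[4])$. The equality $\partial_0u_0=0$ reads
$w_2\partial_0a_0=w_3\partial_0a_1$. Since $w_2$ and $w_3$ are coprime, comparing
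degrees gives $\partial_0a_0=\nu w_3a_2$ and $\partial_0a_1=\nu w_2a_2$ for some
$\nu\in\FF$. By \eqref{eq:Shapiro},
$$
\partial\si_0=\nu w_3\,a_2\otimes a_0,\qquad
\partial\si_{01}=\nu(w_3\,a_2\otimes a_1+w_2\,a_2\otimes a_0),
$$
and so, by \eqref{eq:h},
$$
w_3\partial\si_0
=w_2^2\,\partial\si_{01}+\nu(h_6\,a_2\otimes a_0+h_7\,a_2\otimes a_1).
$$
Because $\psi'(\partial\si_{01})=\psi(t^4\si_{01})=0$, this proves
\eqref{eq:Goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Join}]
Write $k=q_1+\dots+q_{\alpha(k)}$ as a sum of distinct powers of two. The join of
the spaces $Y_{q_i}$ is a family of charge $k$. By Proposition \ref{prop:Type}
and Lemma \ref{lem:Depth}, it has depth at least
$\sum_i(4q_i-2)=4k-2\alpha(k)$, and so the pullback of $s_\eps$ to it has a zero.
The first assertion now follows from Proposition \ref{prop:Glue}.

To obtain \eqref{eq:Uniform}, put $b=b^+(X)$ and let $k$ be the least integer
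with $4k>3b+2\log_2(b+2)$. Since $b+4>2\log_2(b+2)$, we have $k\le b+1$. Hence
$\alpha(k)\le\log_2(k+1)\le\log_2(b+2)$, and the first assertion applies.
\end{proof}

\section{Comparing the upper and lower bounds}
\label{sec:Compare}
We first complete the existence theory for $b^+=2$. This requires the leading
term of the obstruction map, which is the one found in \cite{TauIndef,DonConn}.
Define $J:\La^+\RR^4\to\fg$ by
$$
J(\om_0)=\int_{|y|\le1}dy\wedge d\bar y\wedge\om_0.
$$
The components of $dy\wedge d\bar y$ are orthogonal self-dual forms of equal
length, so $J$ is a non-zero multiple of an isometry.

\begin{lem}
\label{lem:Leading}
For $\om\in\sH^+$, we have, uniformly for $c\in\sC_k(\delta)$,
$$
\lim_{\eps\to0}\eps^{-2}\int_Xs_\eps(c)\wedge\om
=\sum_i\la_i^2R_iJ(f_{x_i}^*\om).
$$
\end{lem}

\begin{proof}
Let $A=A_c+Q_c\xi_c$, regarded as a $\fg$-valued one-form on $X-\{x_i\}$. Then
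$A\in L^2$ and $dA=F_A-A\wedge A\in L^1$. Cutting off near the points $x_i$ by
functions whose derivatives tend to zero in $L^2$ shows that
$\int_XdA\wedge\om=0$. As $\|A_c\|_{L^2}\le C\eps$, equations
\eqref{eq:Extended} and \eqref{eq:Size} give
$$
\int_Xs_\eps(c)\wedge\om=-\int_XA\wedge A\wedge\om
=-\int_XA_c\wedge A_c\wedge\om+O(\eps^{5/2}).
$$
The form $I\wedge I$ is integrable on $\RR^4$, and $\rho_i^{-2}\phi_i^*\om$ is
bounded and converges to $f_{x_i}^*\om$ on compact sets, uniformly in $c$.
Finally, if $\om_0$ is constant and self-dual then $F_I\wedge\om_0=0$, so
$$
-\int_{\RR^4}I\wedge I\wedge\om_0=\int_{\RR^4}dI\wedge\om_0
=\lim_{r\to\infty}\int_{|y|=r}I\wedge\om_0=J(\om_0).
$$
The lemma follows.
\end{proof}

\begin{prop}
\label{prop:Two}
If $b^+(X)=2$, then $M^*_k(X,g)$ is non-empty for all $k\ge2$.
\end{prop}

\begin{proof}
Theorem \ref{thm:Main} gives the case $k=2$, so let $k\ge3$. There is a point
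$x_0$ at which evaluation is injective on $\sH^+$. Otherwise, a basis would
satisfy $\om_2=\varphi\om_1$ on an open set where $\om_1\neq0$. Then
$d\varphi\wedge\om_1=0$ would force $d\varphi=0$, contradicting unique
continuation. Center $B$ at $x_0$ and choose the basis so that the vectors
$v_j=J(f_{x_0}^*\om_j)$ are orthonormal.

Identify $\sH^+\otimes\fg$ with $\fg\otimes\CC\cong\operatorname{Sym}^2\CC^2$ by
integrating against $\om_1+i\om_2$. The map
$(\la,R)\mapsto\la^2R(v_1+iv_2)$ is a homeomorphism from $(0,\infty)\times G$
onto the set of non-zero null vectors, which are the squares $n^2$ of non-zero
$n\in\CC^2$. For $\zeta$ in the closed unit ball of $\CC^3$, put
$$
n_1=\dots=n_{k-2}=(1,0),\quad n_{k-1}=(1,\zeta_1),\quad
n_k=(i\sqrt{k-1}+\zeta_2,\zeta_3).
$$
The sum $\Phi(\zeta)=\sum_jn_j^2$ has coordinates
$$
\left(\zeta_2(2i\sqrt{k-1}+\zeta_2),\ \
\zeta_1+(i\sqrt{k-1}+\zeta_2)\zeta_3,\ \ \zeta_1^2+\zeta_3^2\right).
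$$
At a zero of $\Phi$ we have $\zeta_2=0$, then $\zeta_1=-i\sqrt{k-1}\,\zeta_3$,
and then $(2-k)\zeta_3^2=0$. Thus the holomorphic map $\Phi$ vanishes only at the
origin, and so has positive degree on the unit sphere.

Choose distinct points $x_1,\dots,x_k$ near $x_0$, and then choose $\delta$. The
vectors $n_j^2$ determine pairs $(\la_j,R_j)$. Dividing the $\la_j$ by their sum
gives $c(\zeta)\in\sC_k(\delta)$ with $|c(\zeta)|=k$. If the $x_j$ are close
enough to $x_0$ and $\eps$ is small enough, then by Lemma \ref{lem:Leading} the
map $\eps^{-2}s_\eps(c(\zeta))$ is as close as we like to
$(\sum_j\la_j)^{-2}\Phi(\zeta)$. It then has non-zero degree on the unit sphere
and hence has a zero in the ball.
\end{proof}

The lower bounds come from standard examples, which we collect in the following.

\begin{lem}
\label{lem:Empty}
In each of the following cases, there is an $(X,g)$ with $b^+(X)=b$ such that
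$M^*_k(X,g)$ is empty for all the stated values of $k\ge1$:
\begin{enumerate}
\item $b$ is arbitrary and $8k<3(1+b)$;
\item $b=1$ and $k=1$;
\item $b\ge3$ is odd and $k\le3$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take $X=\#^b\CC\PP^2$. For generic $g$, the space $M^*_k(X,g)$ is a
manifold of dimension $8k-3(1+b)$ by \cite{FU}.

In the other cases we use a K\"ahler metric, so that a point of $M^*_k(X,g)$
gives a stable bundle $\sE\cong\sE^*$ with $h^0(\sE)=0$. By Riemann--Roch and
Serre duality,
$$
2\chi(\mathcal{O}_X)-k\le h^0(\sE\otimes K_X).
$$
On $\CC\PP^2$ the right-hand side vanishes, which gives (2).

For (3), let $\pi:X\to\CC\PP^1$ be a relatively minimal elliptic surface with a
section and $\chi(\mathcal{O}_X)=n\ge2$. Then $b^+(X)=2n-1$ and
$K_X=\pi^*\mathcal{O}(n-2)$. If the polarization is an ample class plus a large
multiple of the fiber, then stable bundles with $c_1=0$ and $c_2\le3$ are
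semistable on the generic fiber, \cite[\S5.3]{HL}. Thus $\pi_*\sE$ is a sum of at
most two line bundles, and these have negative degree because $h^0(\sE)=0$.
Hence $2n-k\le2(n-2)$, contradicting $k\le3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Small}]
The condition $k\ge k_b$ is necessary by Lemma \ref{lem:Empty}. It is sufficient
by \eqref{eq:Taubes} for $b=0,1,3$ and by Proposition \ref{prop:Two} for $b=2$.
\end{proof}

Let $\ka(b)$ be the least $k$ such that every $(X,g)$ with $b^+(X)=b$ has
$M^*_\ell(X,g)\neq\emptyset$ for some $1\le\ell\le k$. Theorem \ref{thm:Main} and
Lemma \ref{lem:Empty} give
$$
\ka(0)=1,\qquad\ka(1)=\ka(2)=2,\qquad\ka(3)=\ka(5)=4.
$$
Together with Theorem \ref{thm:Join}, they also give
$$
\frac38\le\liminf_{b\to\infty}\frac{\ka(b)}b\le\frac12,
\qquad
\limsup_{b\to\infty}\frac{\ka(b)}b\le\frac34,
$$
where \eqref{eq:Taubes} gives $\frac43$ for both upper bounds. The zero found in
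the proof of Theorem \ref{thm:Join} may lie where some of the scales vanish,
which is why that theorem does not specify the charge. Our arguments thus leave
the following open.

\begin{ques}
Does $\ka(b)/b$ tend to $\frac38$? Under the hypothesis of Theorem
\ref{thm:Join}, is $M^*_k(X,g)$ itself always non-empty?
\end{ques}

\end{document}
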